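\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Hl}{\{ H_\lambda \}_{\lambda \in \Lambda}}
\newcommand{\Tp}{{\rm Th}^{+}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\hth}{\widehat{\theta}}

\begin{document}

\title{On the positive theory and the Diophantine problem of torsion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an infinite finitely generated torsion group that has decidable Diophantine problem and the same positive theory as a non-abelian free group. It follows that the positive theory of the class of torsion groups is decidable. The main step is a criterion for an unsolvable system of equations over a relatively hyperbolic group to remain unsolvable after Dehn filling. The criterion also solves the Diophantine problem in groups hyperbolic relative to virtually abelian subgroups, with no restriction on torsion.
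\end{abstract}

\section{Introduction}

A first order sentence in the language of groups is {\it positive} if it is built from equations by means of $\wedge$, $\vee$, $\forall$, and $\exists$. For a group or a class of groups $\mathcal C$, let $\Tp(\mathcal C)$ be the set of positive sentences valid in $\mathcal C$. Merzlyakov \cite{Mer} proved that all non-abelian free groups have the same positive theory, and Makanin \cite{Mak} proved that it is decidable. Positive sentences pass to quotients, so
$$
\Tp(F_2)\subseteq \Tp(G)
$$
for every group $G$. In the case of equality, $G$ is said to have {\it trivial positive theory}.

All acylindrically hyperbolic groups have trivial positive theory \cite{AF}. Casals-Ruiz, Garreta, and de la Nuez Gonz\'alez \cite[Question 9.11]{CGN} asked for non-amenable examples without non-cyclic free subgroups and proposed Golod--Shafarevich groups as candidates. Coulon, Fournier-Facio, and Ho \cite{CFH} found torsion-free examples. They also observed that a torsion group with no elements of some prime order $p$ satisfies $\forall x\,\exists y\, (x=y^p)$. Thus $p$-groups, like groups of finite exponent, never have trivial positive theory. This leaves open whether any torsion group does.

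A related problem is algorithmic. The {\it Diophantine problem} in a finitely generated group $G$ asks whether a given finite system of equations with constants from $G$ has a solution in $G$. It is decidable in hyperbolic groups \cite{RS,DG}. For torsion groups, quadratic equations are decidable in the Grigorchuk group \cite{LMU}, and Coulon and Sela \cite{CS} described the solutions of certain systems in Burnside groups whose exponent is large in terms of the system. To our knowledge, no infinite finitely generated torsion group was known to have decidable Diophantine problem. Our main result settles both existence problems.

\begin{thm}\label{main}
Every non-elementary hyperbolic group $G$ has an infinite torsion quotient $T$ with the following properties.
\begin{enumerate}
\item[a)] $T$ has trivial positive theory.
\item[b)] The Diophantine problem in $T$ is decidable.
\end{enumerate}
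One can make $T$ lacunary hyperbolic. If $G$ is virtually compact special (e.g., free), one can make $T$ residually finite as well.
\end{thm}

By a), the exponent of $T$ is infinite, so the theorem does not apply to free Burnside groups.

Let $\mathcal T$ and $\mathcal F$ be the classes of torsion and finite groups. Their universal theories are distinct \cite{O09} and undecidable \cite{Slo,O09}. For positive theories we obtain the following.

\begin{cor}\label{class}
We have $\Tp(F_2)=\Tp(\mathcal T)\subsetneqq\Tp(\mathcal F)$. In particular, $\Tp(\mathcal T)$ is decidable.
\end{cor}

As in the construction of Gromov and Olshanskii \cite{Ols}, we obtain $T$ by imposing relations $g^n=1$ one at a time. The difficulty is that such relations create solutions. For example, $y^2=a^2b^2$ has no solution in $F(a,b)$, but has one modulo $(a^2b^2)^n$ for every odd $n$. For this reason the lifting theorem of \cite{CFH} excludes relators that are proper powers, and that of \cite{CS} restricts the system. Both also start from a torsion-free group. We show that all obstructions lie in the subgroups being filled. From now on, a {\it system over} a group is a finite system of equations with constants from that group.

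\begin{thm}\label{fill}
Let $G$ be hyperbolic relative to a finite collection $\Hl$, and let $\Sigma$ be a system over $G$ with no solution in $G$. Then there are finite sets $\mathcal A_\lambda\subseteq H_\lambda\setminus\{1\}$ and finite families $\mathcal E_\lambda$ of systems over $H_\lambda$ with the following property. Suppose that subgroups $N_\lambda\lhd H_\lambda$ satisfy
\begin{enumerate}
\item[a)] $N_\lambda\cap \mathcal A_\lambda=\emptyset$;
\item[b)] every system from $\mathcal E_\lambda$ that is solvable in $H_\lambda/N_\lambda$ is solvable in $H_\lambda$.
\end{enumerate}
Then $\Sigma$ has no solution in $G/\nc{\bigcup_\lambda N_\lambda}$.
\end{thm}

Like Rips and Sela \cite{RS}, we view a solution as a collection of geodesic triangles. In place of their canonical representatives we use a summability estimate for projections to peripheral cosets. It turns a solution in the quotient into a solution in $G$, which need not be a preimage of the original one.

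Dahmani \cite{Dah} proved that equations and inequations are decidable in torsion-free groups hyperbolic relative to virtually abelian subgroups. For equations, our last theorem removes the assumption on torsion.

\begin{thm}\label{rel}
Let $G$ be a finitely generated group hyperbolic relative to finitely many virtually abelian subgroups.
\begin{enumerate}
\item[a)] A system over $G$ is solvable in $G$ if and only if it is solvable in every torsion quotient of $G$.
\item[b)] The Diophantine problem in $G$ is decidable.
\end{enumerate}
\end{thm}

Part a) fails for finite quotients, even when $G$ is free \cite{CK}.

\section{Relatively hyperbolic groups}

We use the terminology of \cite{O06}. Let $G$ be hyperbolic relative to a finite collection $\Hl$, and fix a finite relative presentation
$$
G=\langle X,\ H_\lambda\ (\lambda\in\Lambda)\mid \mathcal R\rangle .
$$
The set $X$ can be chosen to contain any given finite subset of $G$. Let $M\ge 1$ bound the lengths of the words in $\mathcal R$. Let $\Omega_\lambda\subseteq H_\lambda$ consist of the $H_\lambda$-letters of these words and their inverses.

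Given $N_\lambda\lhd H_\lambda$, put $P_\lambda=H_\lambda/N_\lambda$. The {\it filling} $Q=G/\nc{\bigcup_\lambda N_\lambda}$ is the quotient of
$$
F=F(X)\ast(\ast_{\lambda}P_\lambda)
$$
by the images $\overline R$ of the words $R\in\mathcal R$. We say that a statement holds for {\it deep} fillings if it holds whenever the $N_\lambda$ avoid some fixed finite set of nontrivial elements.

The next result combines Theorem 1.1 and Lemma 5.3 of \cite{O07}. For torsion-free groups, parts a) and b) were proved independently in \cite{GM}.

\begin{thm}[Osin]\label{osin}
There is an integer $C\ge1$ such that, for every finite set $S\subseteq G$, all deep fillings have the following properties.
\begin{enumerate}
\item[a)] Each $P_\lambda$ embeds in $Q$, and $Q$ is hyperbolic relative to $\{P_\lambda\}_{\lambda\in\Lambda}$.
\item[b)] The map $G\to Q$ is injective on $S$.
\item[c)] If a word $W$ of length $\ell$ in the alphabet $X^{\pm1}\sqcup\bigsqcup_\lambda (P_\lambda\setminus\{1\})$ represents $1$ in $Q$, then in $F$ we have
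\begin{equation}\label{area}
W=\prod_{i=1}^k f_i\overline R_i^{\,\pm1}f_i^{-1},\qquad f_i\in F,\quad R_i\in\mathcal R,\quad k\le C\ell .
\end{equation}
\end{enumerate}
\end{thm}

In the rest of this section $Q$ is a deep filling. None of the constants below depends on the filling.

Let $\Gamma$ be the Cayley graph of $Q$ with respect to the alphabet in c), and let $d$ be its metric. If $W$ labels a loop in $\Gamma$, then (\ref{area}) determines loops $r_1,\ldots,r_k$ labelled by the words $\overline R_i^{\,\pm1}$. We call them the {\it relator loops} of the given loop. They have at most $MC\ell$ edges in total.

Part c) gives a linear isoperimetric inequality for $\Gamma$ in which both the constant and the perimeters of cells are bounded in terms of $C$ and $M$; see the proof of \cite[Theorem 2.53]{O06}, and compare \cite[Section 2]{AGM}. By \cite[III.H.2.9]{BH}, $\Gamma$ is hyperbolic with a constant depending only on $C$ and $M$. We may therefore fix an integer $\delta\ge1$ such that geodesic triangles are $\delta$-thin, every vertex on a side of a geodesic quadrangle is within $2\delta$ of a vertex on one of the other sides, and Gromov products satisfy
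\begin{equation}\label{four}
(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta .
\end{equation}

A {\it coset} means a left coset $v=gP_\lambda$ together with its index $\lambda$. We write $H_v=H_\lambda$ and $P_v=P_\lambda$. An {\it edge of $v$} is an edge with ends in $v$ labelled by a letter from $P_\lambda$. Cosets have diameter at most $1$, so a geodesic contains at most one edge of each coset. For $h$ in $H_\lambda$ or in $P_\lambda$, let $|h|\in[0,\infty]$ be its word length with respect to $\Omega_\lambda$ or the image of $\Omega_\lambda$, respectively.

For each coset $v$ choose a point $\pi_v(1)\in v$ nearest to $1$, and put
$$
\pi_v(x)=x\,\pi_{x^{-1}v}(1),\qquad \theta_v(x,y)=\pi_v(x)^{-1}\pi_v(y)\in P_v .
$$
Then $\pi_v(x)$ is a point of $v$ nearest to $x$, and
\begin{equation}\label{coc}
\theta_v(x,y)\theta_v(y,z)=\theta_v(x,z),\qquad \theta_{gv}(gx,gy)=\theta_v(x,y).
\end{equation}

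The first lemma is a standard consequence of the estimate for isolated components \cite[Lemma 2.27]{O06}. We prove it to show that its constant is uniform.

\begin{lem}\label{proj}
Let $K=MC(16\delta+6)$. If some geodesic $\gamma$ from $x$ to $y$ contains no edge of $v$, then $|\theta_v(x,y)|\le K$.
\end{lem}

\begin{proof}
Suppose first that a loop of length $\ell$ contains exactly one edge $e$ of $v$. Assign to each path the $0$-chain $\sum(q-p)$, summed over the edges $p\to q$ of $v$ on this path. This chain depends only on the initial vertex of the path and on the element of $F$ represented by its label. By (\ref{area}), the difference of the ends of $e$ is the sum of the chains of the relator loops. Hence the ends of $e$ are connected by edges of $v$ lying on the relator loops, and the label $h$ of $e$ satisfies $|h|\le MC\ell$.

Now let $p=\pi_v(x)$ and $q=\pi_v(y)$ be distinct. It suffices to join them by a path of length at most $16\delta+5$ with no edge of $v$. Choose geodesics $\alpha=[p,x]$ and $\beta=[q,y]$. The vertex of $\alpha$ at distance $i$ from $p$ is at distance $i$ from $v$, and similarly for $\beta$.

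There is a path of length at most $4\delta+1$, with no edge of $v$, from $p$ to a vertex $a\in\gamma\cup\beta$. Indeed, if $d(p,x)\le2\delta$, take $\alpha$. Otherwise follow $\alpha$ for $2\delta+1$ steps, and then go in at most $2\delta$ steps to another side of the quadrangle formed by $\alpha,\gamma,\beta$ and an edge from $q$ to $p$. These last steps cannot reach $v$. In the same way, join $q$ to a vertex $b\in\gamma\cup\alpha$.

If $a\in\beta$, continue from $a$ to $q$ along $\beta$, which takes at most $4\delta+2$ steps. The case $b\in\alpha$ is symmetric. Otherwise join $a$ to $b$ along $\gamma$, which takes at most $8\delta+3$ steps.
\end{proof}

Put
$$
L=3\delta+3,\qquad D_0=(MCL+2)K,\qquad D=2D_0+1 .
$$
We assume from now on that no $N_\lambda$ contains an element $h\ne1$ with $|h|\le3D$. This excludes finitely many elements.

Call $h\in P_\lambda$ {\it short} if $|h|\le D$, and {\it long} otherwise. A short element $h$ has a unique preimage $\widehat h\in H_\lambda$ of length at most $D$, and $|\widehat h|=|h|$. The map $h\mapsto\widehat h$ commutes with inversion, and
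\begin{equation}\label{hat}
\widehat{h_1h_2}=\widehat h_1\widehat h_2\quad\text{whenever $h_1$, $h_2$, and $h_1h_2$ are short.}
\end{equation}
When $\theta_v(x,y)$ is short, we denote this preimage of it by $\hth_v(x,y)$.

Let $\gamma$ be a geodesic from $x$ to $y$. A {\it marking} of $\gamma$ is a family $\tau=(\tau_v)$, indexed by all cosets, such that $\tau_v\in H_v$ and $\tau_v=\hth_v(x,y)$ whenever $\theta_v(x,y)$ is short. If $\theta_v(x,y)$ is long, $\tau_v$ is an arbitrary element of $H_v$.

The {\it value} $[\gamma,\tau]\in G$ is the following product over the edges of $\gamma$. An edge labelled by a letter of $X^{\pm1}$ contributes that letter. An edge $p\to q$ of a coset $v$ contributes
\begin{equation}\label{value}
\hth_v(p,x)\,\tau_v\,\hth_v(y,q).
\end{equation}
The outer factors are defined, and have length at most $K$, by Lemma \ref{proj}. By (\ref{coc}), translating $\gamma$ together with its marking does not change the value.

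\begin{lem}\label{tri}
Let $\gamma_1\gamma_2\gamma_3$ be a geodesic triangle in $\Gamma$, and let $\tau^i$ be a marking of $\gamma_i$. If $\tau^1_v\tau^2_v\tau^3_v=1$ for every coset $v$, then
$$
[\gamma_1,\tau^1]\,[\gamma_2,\tau^2]\,[\gamma_3,\tau^3]=1\quad\text{in } G.
$$
\end{lem}

\begin{proof}
Let $\gamma_i$ go from $x_i$ to $x_{i+1}$, with indices modulo $3$. For each $i$ and each integer $0\le j\le (x_{i-1}|x_{i+1})_{x_i}$, take the vertices at distance $j$ from $x_i$ on the two adjacent sides and join them by a geodesic. These geodesics cut the triangle into loops of length at most $L$, which we call {\it cells}.

Let $Y$ be the set of vertices reachable from a cell by at most $MCL$ edges labelled by letters of $X^{\pm1}$ or by images of elements of $\bigcup_\lambda\Omega_\lambda$. We claim that for every $p\in Y$ and every coset $v$ there is $i$ such that
\begin{equation}\label{hull}
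|\theta_v(x_i,p)|\le D_0 .
\end{equation}
If $p$ lies on a geodesic $[a,b]$, then one of $[a,p]$ and $[p,b]$ has no edge of $v$. Thus $|\theta_v(a,p)|\le K$ or $|\theta_v(b,p)|\le K$. Using this twice gives the bound $2K$ in (\ref{hull}) for vertices of cells. Each further edge of the allowed kind moves the projection by at most $1$ if it is an edge of $v$, and by at most $K$ otherwise. This proves the claim.

Put $c^1_v=1$, $c^2_v=\tau^1_v$, and $c^3_v=\tau^1_v\tau^2_v$. Then $(c^i_v)^{-1}c^{i+1}_v=\tau^i_v$ for all $i$. Hence $(c_v^i)^{-1}c_v^j=\hth_v(x_i,x_j)$ whenever $\theta_v(x_i,x_j)$ is short. For $p\in Y\cap v$ choose $i$ satisfying (\ref{hull}) and set
$$
\kappa_v(p)=c^i_v\,\hth_v(x_i,p)\in H_v .
$$

Suppose that $p,q\in Y\cap v$, with chosen indices $i,j$, and that $p^{-1}q$ is the image of $\omega\in\Omega_\lambda\cup\{1\}$, where $\lambda$ is the index of $v$. The element $\hth_v(x_i,p)\,\omega\,\hth_v(q,x_j)$ has length at most $D$ and maps to $\theta_v(x_i,x_j)$. It therefore equals $(c_v^i)^{-1}c_v^j$, which means that
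\begin{equation}\label{omega}
\kappa_v(p)^{-1}\kappa_v(q)=\omega .
\end{equation}
Taking $p=q$ and $\omega=1$, we see that $\kappa_v(p)$ does not depend on the choice of $i$.

For an edge $e\colon p\to q$ with ends in $Y$, define $\mu(e)\in G$ to be its label if this lies in $X^{\pm1}$, and to be $\kappa_v(p)^{-1}\kappa_v(q)$ if $e$ is an edge of $v$. Extend $\mu$ multiplicatively to paths. For an edge $p\to q$ of $v$ on $\gamma_i$, we may compute $\kappa_v(p)$ from $x_i$ and $\kappa_v(q)$ from $x_{i+1}$. The result is (\ref{value}), so $\mu(\gamma_i)=[\gamma_i,\tau^i]$. It remains to show that $\mu(w)=1$ for each cell $w$.

Let $r_1,\ldots,r_k$ be the relator loops of $w$. Let $Z$ be the vertex set of the connected component of $w\cup r_1\cup\ldots\cup r_k$ that contains $w$. Then $Z\subseteq Y$, and each $r_j$ has either all or none of its vertices in $Z$.

We define a labelling $\mu'$ of all edges of $\Gamma$. An edge with label in $X^{\pm1}$ receives its label if both ends are in $Z$, and receives $1$ otherwise. An edge $p\to q$ of $v$ receives $\kappa'_v(p)^{-1}\kappa'_v(q)$, where $\kappa'_v$ equals $\kappa_v$ on $Z\cap v$ and equals $1$ on $v\setminus Z$. Products over consecutive edges of one coset telescope. Hence the value of $\mu'$ on a path depends only on its initial vertex and on the element of $F$ represented by its label.

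If $r_j$ misses $Z$, all its edges receive $1$. Otherwise $\mu'(r_j)=R_j^{\pm1}=1$ in $G$ by (\ref{omega}). Now (\ref{area}) gives $\mu(w)=\mu'(w)=1$.
\end{proof}

To find suitable markings, we must control products of arbitrarily many short elements. For a coset $v$ put
$$
(y|z)_v=\min_{o\in v}\,(y|z)_o,\qquad \rho_v(y,z)=2^{-(y|z)_v/(2\delta)} .
$$
If a geodesic $[y,z]$ meets $v$, then $\rho_v(y,z)=1$. By Lemma \ref{proj},
\begin{equation}\label{small}
\rho_v(y,z)<1\quad\Longrightarrow\quad \theta_v(y,z)\text{ is short.}
\end{equation}

\begin{lem}\label{sum}
Let $A=\sum_{k\ge0}2^{-(k-2)/(2\delta)}$. For any $x,y,z\in Q$ we have $\sum_v\rho_v(y,z)\le A$, where $v$ ranges over the cosets for which both $\theta_v(x,y)$ and $\theta_v(x,z)$ are long.
\end{lem}

\begin{proof}
Fix geodesics $[x,y]$ and $[x,z]$. Each coset $v$ in the sum has an edge on both of them. Let $p$ and $q$ be the initial vertices of these edges, and let $m_v=d(x,p)$. The integers $m_v$ are pairwise distinct. Since $d(p,q)\le1$, we have
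$$
d(y,z)\le d(y,p)+1+d(q,z)\le d(x,y)+d(x,z)-2m_v+2 .
$$
Thus the numbers $k_v=(y|z)_x-m_v+1$ are non-negative and differ from one another by nonzero integers. For $o\in v$ we have $d(x,o)\le m_v+1$, so
$$
(y|z)_o\ge (y|z)_x-m_v-1=k_v-2 .
$$
Summing over $v$ gives the bound.
\end{proof}

The proof of the next lemma starts with the chain inequality used to construct visual metrics; see \cite[III.H.3]{BH}.

\begin{lem}\label{chain}
Let $q_0,\ldots,q_r\in Q$. Suppose that all $\theta_v(q_{j-1},q_j)$ are short and that $\sum_{j}\rho_v(q_{j-1},q_j)\le S$. Then
$$
\big|\hth_v(q_0,q_1)\cdots\hth_v(q_{r-1},q_r)\big|\le(4S+1)D .
$$
\end{lem}

\begin{proof}
Call $\rho_v(q_{j-1},q_j)$ the weight of the $j$th step. By (\ref{four}),
$$
\rho_v(x,z)\le\sqrt2\,\max\{\rho_v(x,y),\rho_v(y,z)\}.
$$
We first show by induction on $j-i>0$ that $\rho_v(q_i,q_j)\le2s$, where $s$ is the total weight of the steps from $q_i$ to $q_j$. Choose a step such that the parts before and after it have weight at most $s/2$ each. The ends of this step, and of each nonempty part, satisfy $\rho_v\le s$. At most two applications of the displayed inequality complete the induction.

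Call a block of consecutive steps {\it light} if its weight is less than $1/2$. By (\ref{small}), $\theta_v$ is short on any two points of a light block. By (\ref{hat}), the product of the elements $\hth_v(q_{j-1},q_j)$ over such a block is $\hth_v$ of its ends, so it has length at most $D$.

Starting from $q_0$, repeatedly cut off the shortest block of weight at least $1/2$. We obtain at most $2S$ blocks and a light remainder. Each block consists of a light block, possibly empty, and one more step. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
Introduce new unknowns for $1$, for the constants, for inverses, and for the prefixes of the equations. This replaces $\Sigma$ by a system in unknowns $z_1,\ldots,z_m$ that consists of $t\ge1$ equations $z_iz_jz_k=1$ and some equations $z_i=c_i$ with $c_i\in G$, at most one for each $i$. The two systems are solvable in the same quotients of $G$.

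Choose $X$ to contain the nontrivial $c_i$. Choose the sets $\mathcal A_\lambda$ so that condition a) ensures all the preceding assumptions on the filling, and so that the nontrivial $c_i$ stay nontrivial in $Q$. Put
$$
B=(12tA+1)D .
$$
Fix $\lceil3tA\rceil$ unknowns. Let $\mathcal E_\lambda$ consist of all sets of equations $W_1W_2W_3=1$ in these unknowns in which each $W_l$ is either a constant from $H_\lambda$ of length at most $D$, or has the form $(aub)^{\pm1}$ with $u$ an unknown, $a,b\in H_\lambda$, and $|a|,|b|\le B$. This family is finite.

Assume a) and b), and suppose that $(g_1,\ldots,g_m)$ solves $\Sigma$ in $Q$. We will construct a solution in $G$. Choose a geodesic $\gamma_i$ from $1$ to $g_i$. If $\Sigma$ contains $z_i=c_i$, take the edge labelled by $c_i\in X$, or the trivial path if $c_i=1$. Each equation $E\colon z_iz_jz_k=1$ gives a geodesic triangle $\Delta_E$ with sides $\gamma_i$, $g_i\gamma_j$, and $g_ig_j\gamma_k$.

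\medskip
{\it Step 1: equations for the markings.} For each pair $u=(i,v)$ introduce an unknown $\tau(u)\in H_v$, and put $\theta(u)=\theta_v(1,g_i)$. For each $E$ as above and each coset $v$ consider the equation
\begin{equation}\label{Ev}
\tau(i,v)\;\tau(j,g_i^{-1}v)\;\tau\big(k,(g_ig_j)^{-1}v\big)=1 .
\end{equation}
Its three terms correspond to the sides of $\Delta_E$. By (\ref{coc}), the elements $\theta(u)$ satisfy all these equations in the groups $P_\lambda$.

Call $u$ short or long according to $\theta(u)$. There are finitely many long pairs, since $\gamma_i$ contains an edge of $v$ whenever $(i,v)$ is long. For short $u$ set $\tau(u)=\widehat{\theta(u)}$. Equations (\ref{Ev}) with three short terms then hold by (\ref{hat}). The other equations form a finite system $\mathcal S$ in the long unknowns.

It suffices to solve $\mathcal S$ in the groups $H_\lambda$. Indeed, a solution gives a marking $\tau(i,\cdot)$ of each $\gamma_i$. The values $[\gamma_i,\tau(i,\cdot)]$ satisfy the equations $z_iz_jz_k=1$ by Lemma \ref{tri}, and the equations $z_i=c_i$ by the choice of $\gamma_i$.

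\medskip
{\it Step 2: a weighted graph.} Let $\mathcal G$ be the graph whose vertices are the long pairs and whose edges are the equations (\ref{Ev}) with exactly two long terms. Loops and multiple edges are allowed. Give the edge indexed by $(E,v)$ the weight $\rho_v(y,z)$, where $y,z$ are the ends of the side of $\Delta_E$ corresponding to the short term. Lemma \ref{sum}, applied at each corner of each triangle, shows that the total weight of $\mathcal G$ is at most $3tA$.

If all three terms of (\ref{Ev}) are long, then $\rho_v=1$ on the ends of every side of $\Delta_E$. By the same lemma, there are at most $tA$ such equations.

\medskip
{\it Step 3: elimination.} Choose a root and a spanning tree in each component of $\mathcal G$. We claim that for every vertex $u$ in the component with root $u_0$, the equations of the tree yield
\begin{equation}\label{elim}
\tau(u)=\big(a_u\,\tau(u_0)\,b_u\big)^{\pm1},\qquad |a_u|,|b_u|\le B .
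\end{equation}

Let $u_0,u_1,\ldots,u_r=u$ be the path in the tree. Write $u_l=(i_l,v_l)$ and $v=v_0$. We lay out the corresponding triangles around the single coset $v$. More precisely, we construct $f_l\in Q$ with $f_lv_l=v$, together with an ordering $(p_l,q_l)$ of the ends of $f_l\gamma_{i_l}$.

Start with $f_0=1$ and $(p_0,q_0)=(1,g_{i_0})$. Suppose that the edge between $u_{l-1}$ and $u_l$ is indexed by $(E,v')$. The corresponding sides of $\Delta_E$ are $h\gamma_{i_{l-1}}$ and $h'\gamma_{i_l}$, where $hv_{l-1}=h'v_l=v'$. Translate $\Delta_E$ by $f_{l-1}h^{-1}$ and put $f_l=f_{l-1}h^{-1}h'$. This takes $v'$ to $v$ and takes the two sides to $f_{l-1}\gamma_{i_{l-1}}$ and $f_l\gamma_{i_l}$. Their common corner is $p_{l-1}$ or $q_{l-1}$. In the first case put $p_l=p_{l-1}$ and let $q_l$ be the third corner. In the second put $q_l=q_{l-1}$ and let $p_l$ be the third corner.

Let $\sigma_l=\tau(u_l)$ if $p_l$ is the initial vertex of $f_l\gamma_{i_l}$, and $\sigma_l=\tau(u_l)^{-1}$ otherwise. The equation of our edge now reads
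$$
\sigma_l=\hth_v(p_l,p_{l-1})\;\sigma_{l-1}\;\hth_v(q_{l-1},q_l).
$$
One outer factor is trivial and the other comes from the short term. Consequently $\sigma_r=a_u\tau(u_0)b_u$, where
$$
a_u=\hth_v(p_r,p_{r-1})\cdots\hth_v(p_1,p_0),\qquad b_u=\hth_v(q_0,q_1)\cdots\hth_v(q_{r-1},q_r).
$$
Omit from $q_0,\ldots,q_r$ the steps of the second case, at which the point does not move. For each remaining step, $\rho_v(q_{l-1},q_l)$ is the weight of the corresponding edge of $\mathcal G$. These edges are distinct, so their weights sum to at most $3tA$. Lemma \ref{chain} gives $|b_u|\le B$. The same argument applies to $a_u$, and (\ref{elim}) is proved.

\medskip
{\it Step 4: solving the remaining equations.} Substitute (\ref{elim}) into all equations of $\mathcal S$. We obtain a system $\mathcal S'$ in the root unknowns. The elements $\theta(u)$ satisfy the equations of the trees, and hence (\ref{elim}), in the groups $P_\lambda$. So their values at the roots solve $\mathcal S'$ in these groups.

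An equation of $\mathcal S$ with at most two long terms turns into an equation in a single root. The other equations involve at most $3tA$ roots altogether, and each equation involves only one index $\lambda$. Therefore $\mathcal S'$ splits into subsystems with pairwise disjoint sets of unknowns, each of which belongs to some $\mathcal E_\lambda$ after renaming its unknowns. By b), each subsystem has a solution in the corresponding $H_\lambda$. Formula (\ref{elim}) extends these solutions to a solution of $\mathcal S$. By Step 1, $\Sigma$ is solvable in $G$, a contradiction.
\end{proof}

\section{Torsion groups}

We say that a statement holds for {\it sufficiently divisible} $n$ if it holds for all positive multiples of some positive integer. The following elementary fact provides condition b) of Theorem \ref{fill}.

\begin{lem}\label{ab}
Let $J$ be a finitely generated free abelian normal subgroup of finite index in a group $H$. A system over $H$ with no solution in $H$ has no solution in $H/J^n$ for sufficiently divisible $n$.
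\end{lem}

\begin{proof}
Write each unknown as $s_ia_i$, where $s_i$ lies in a fixed transversal and $a_i\in J$. There are finitely many tuples $(s_i)$ that solve the system modulo $J$. For each of them the system takes the form $\phi(a)=b$, where $\phi$ is a homomorphism between finite direct powers of $J$. By assumption, $b$ has nonzero image in the finitely generated abelian group ${\rm Coker}\,\phi$. For sufficiently divisible $n$ this image is not divisible by $n$, so $\phi(a)=b$ has no solution modulo $n$.
\end{proof}

\begin{prop}\label{div}
Let $G$ be hyperbolic relative to a finite collection $\Hl$, and let $J_\lambda\lhd H_\lambda$ be finitely generated free abelian subgroups of finite index. Let $\mathcal U$ be a finite set of systems over $G$, each unsolvable in $G$. For sufficiently divisible $n$, the group $G/\nc{\bigcup_\lambda J_\lambda^n}$ is hyperbolic and no system from $\mathcal U$ is solvable in it.
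\end{prop}

\begin{proof}
The subgroups $J_\lambda^n$ avoid any given finite set of nontrivial elements once $n$ is large. By Theorem \ref{osin}, the quotient is then hyperbolic relative to finite subgroups, and so is hyperbolic. Apply Theorem \ref{fill} to each member of $\mathcal U$, and Lemma \ref{ab} to each unsolvable system in the resulting families $\mathcal E_\lambda$.
\end{proof}

The next result is needed only for residual finiteness; see \cite{Wise} and \cite{AGM2}.

\begin{thm}[Wise]\label{wise}
Let $G$ be a virtually compact special hyperbolic group that is hyperbolic relative to a subgroup $H$. There is a finite index subgroup $H'\le H$ such that $G/\nc{N}$ is virtually compact special for every finite index normal subgroup $N$ of $H$ contained in $H'$.
\end{thm}

\begin{lem}\label{step}
Let $G$ be a non-elementary hyperbolic group, $g\in G$, and $\mathcal U$ a finite set of systems over $G$, each unsolvable in $G$. For sufficiently divisible $n$, the group $G/\nc{g^n}$ is non-elementary hyperbolic and no system from $\mathcal U$ is solvable in it. If $G$ is virtually compact special, then so is $G/\nc{g^n}$ for sufficiently divisible $n$.
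\end{lem}

\begin{proof}
We may assume that $g$ has infinite order. Then $G$ is hyperbolic relative to the maximal virtually cyclic subgroup $E(g)$ containing $g$ \cite[Theorem 7.11]{Bow}, and some $\langle g^m\rangle$ with $m\ge1$ is normal in $E(g)$. Proposition \ref{div} and Theorem \ref{wise} give all the claims except that the quotient is non-elementary.

Choose $f_1,f_2$ of infinite order such that no two of $g,f_1,f_2$ have conjugate nontrivial powers. By the same theorem of \cite{Bow}, $G$ is hyperbolic relative to $\{E(g),E(f_1),E(f_2)\}$. Apply Theorem \ref{osin} with the kernels $\langle g^n\rangle$, $\{1\}$, $\{1\}$. The groups $E(f_1)$ and $E(f_2)$ embed in the quotient as two members of a peripheral collection, so their intersection is finite \cite[Proposition 2.36]{O06}. Since both are infinite, the quotient is not virtually cyclic.
\end{proof}

A positive sentence is called {\it nontrivial} if it fails in $F_2$. We use the following known results.

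\begin{thm}\label{known}
\begin{enumerate}
\item[a)] {\rm (Andr\'e, Fruchter \cite{AF})} Every non-elementary hyperbolic group has trivial positive theory.
\item[b)] {\rm (Casals-Ruiz, Garreta, de la Nuez Gonz\'alez \cite[Theorem F]{CGN})} A group that satisfies a nontrivial positive sentence satisfies a nontrivial positive $\forall\exists$-sentence.
\item[c)] {\rm (Dahmani, Guirardel \cite{DG})} There is an algorithm that, given a finite presentation of a hyperbolic group and a system over it, decides whether the system is solvable.
\item[d)] {\rm (Papasoglu \cite{Pap})} There is a procedure that halts exactly on the finite presentations of hyperbolic groups, and then returns a hyperbolicity constant.
\end{enumerate}
\end{thm}

One can also decide whether a given hyperbolic group is non-elementary: compute its ShortLex automatic structure \cite{Eps} and check whether the regular language of normal forms grows exponentially.

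\begin{proof}[Proof of Theorem \ref{main}]
Fix a finite presentation of $G_0=G$ with generating set $S$. Constants in systems will be written as words in $S^{\pm1}$. Choose computable enumerations $w_1,w_2,\ldots$ of all such words, $\Sigma_1,\Sigma_2,\ldots$ of all systems, and $\Phi_1,\Phi_2,\ldots$ of all nontrivial positive $\forall\exists$-sentences. The last enumeration exists by \cite{Mak}.

We compute finite presentations, on the generators $S$, of non-elementary hyperbolic groups
$$
G_0\to G_1\to G_2\to\ldots
$$
and finite sets of systems $\mathcal U_0\subseteq\mathcal U_1\subseteq\ldots$ such that no member of $\mathcal U_k$ is solvable in $G_k$. For $\mathcal U_0$ we may take any finite set of systems unsolvable in $G$. Given $G_{k-1}$ and $\mathcal U_{k-1}$, form $\mathcal U_k$ by making three additions to $\mathcal U_{k-1}$.

\begin{enumerate}
\item[1)] Decide whether $\Sigma_k$ is solvable in $G_{k-1}$. If it is not, add it.

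\item[2)] Write $\Phi_k$ as $\forall \bar x\,\exists \bar y\,\bigvee_j\Theta_j(\bar x,\bar y)$, where each $\Theta_j$ is a conjunction of equations. By Theorem \ref{known} a), there is a tuple of words $\bar c$ such that none of the systems $\Theta_j(\bar c,\bar y)$ is solvable in $G_{k-1}$. Find such a tuple using Theorem \ref{known} c), and add these systems.

\item[3)] Compute a hyperbolicity constant $\delta_{k-1}\ge1$ for $G_{k-1}$. For every word $w$ of length at most $2k\delta_{k-1}$ that is nontrivial in $G_{k-1}$, add the system $w=1$, which has no unknowns.
\end{enumerate}

By Lemma \ref{step}, there is $n\ge1$ such that $G_{k-1}/\nc{w_k^n}$ is non-elementary hyperbolic and no system from $\mathcal U_k$ is solvable in it. To find one, run the procedure of Theorem \ref{known} d) for all $n$ in parallel, and test the other conditions whenever it halts. Let $G_k$ be the first quotient that passes the tests.

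Let $T$ be the direct limit of the groups $G_k$. It is a torsion group, since $w_k$ has finite order in $G_k$. Verifying a solution of a system uses only finitely many relations, so a system solvable in $T$ is solvable in all but finitely many $G_k$. Hence no member of $\bigcup_k\mathcal U_k$ is solvable in $T$.

By 1), the system $\Sigma_k$ is solvable in $T$ if and only if it is solvable in $G_{k-1}$. The construction is computable, so this decides the Diophantine problem in $T$. By 2), every $\Phi_k$ fails in $T$, and Theorem \ref{known} b) shows that $T$ has trivial positive theory. In particular $T$ satisfies no law $x^n=1$, so it is infinite. By 3), the map $G_{k-1}\to G_k$ is injective on the ball of radius $k\delta_{k-1}$. Thus the ratio of the hyperbolicity constant to the injectivity radius tends to zero, and $T$ is lacunary hyperbolic by \cite[Theorem 1.1]{OOS}; the same device is used in \cite[Section 3]{O09}.

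Finally suppose that $G$ is virtually compact special. We then keep all $G_k$ virtually compact special, and hence residually finite. We also keep a growing finite list of homomorphisms from the current group to finite groups. At step $k$, if $w_k\ne1$ in $G_{k-1}$, find such a homomorphism that does not kill $w_k$ and add it to the list. When choosing $n$, require in addition that all listed homomorphisms kill $w_k^n$ and that the quotient be virtually compact special.

These requirements hold for sufficiently divisible $n$ by Lemma \ref{step}. The first is decidable. The second can be confirmed, when true, by searching for an isomorphism between a finite index subgroup and the fundamental group of a finite special cube complex. So the construction remains computable. All listed homomorphisms factor through $T$, and every nontrivial element of $T$ survives under one of them.
\end{proof}

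\begin{proof}[Proof of Corollary \ref{class}]
For $T$ as in Theorem \ref{main} we have
$$
\Tp(F_2)\subseteq\Tp(\mathcal T)\subseteq\Tp(T)=\Tp(F_2).
$$
Decidability follows from \cite{Mak}. Clearly $\Tp(\mathcal T)\subseteq\Tp(\mathcal F)$. Coulbois and Khelif \cite{CK} found a system $\Theta(\bar a,\bar y)$ over a free group $F(\bar a)$ that is solvable in every finite quotient but not in $F(\bar a)$. The sentence $\forall\bar x\,\exists\bar y\;\Theta(\bar x,\bar y)$ is therefore nontrivial and holds in all finite groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rel}]
The peripheral subgroups of $G$ are finitely generated \cite{O06}. Hence they are finitely presented, and so is $G$. By Proposition \ref{div}, a system $\Sigma$ unsolvable in $G$ is unsolvable in some hyperbolic quotient $Q$ of $G$.

a) If $Q$ is elementary, Lemma \ref{ab} gives a finite quotient in which $\Sigma$ is unsolvable. Otherwise, apply the construction in the proof of Theorem \ref{main} to $Q$ with $\mathcal U_0=\{\Sigma\}$. This gives a torsion quotient in which $\Sigma$ is unsolvable. The converse is clear.

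b) Given $\Sigma$, run two searches in parallel. The first enumerates tuples of words and consequences of the relations of $G$, and stops when it finds a solution. The second enumerates the quotients of $G$ by finitely many relations. Using Theorem \ref{known} c) and d), it stops when it finds a hyperbolic quotient in which $\Sigma$ is unsolvable. Exactly one of the two searches stops.
\end{proof}

\end{document}
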